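\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Wl}{W_{\mathrm{loc}}}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[Chaos in the Nos\'e equations]{Chaos in the Nos\'e equations for every value of the thermostat mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Nos\'e equations, also known as the Nos\'e--Hoover oscillator, have a horseshoe for every value of the thermostat mass. The flow therefore always has positive topological entropy, and it never has an analytic first integral. We also construct symbolic dynamics on infinitely many symbols, and hence oscillatory orbits. The proof uses neither a small parameter nor a computer. It is based on a heteroclinic cycle at infinity, near which successive amplitudes form a tower of exponentials. We deduce that the unstable manifold of this cycle is nowhere analytic, and that it cannot coincide with its mirror image. An argument with prime ends, which allows for degenerate periodic orbits, then shows that the stable and unstable manifolds cross.
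\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A harmonic oscillator with position $y$ and momentum $x$, coupled to the thermostat of Nos\'e \cite{N} and Hoover \cite{H}, is described by
\begin{equation}\label{nose}
\dot x=-y-xz,\qquad \dot y=x,\qquad \dot z=\mu(x^2-1).
\end{equation}
Here $z$ is a friction coefficient and
\[
\nu:=\mu^{-1}>0
\]
is the mass of the thermostat. The system is the basic test case for deterministic thermostats in molecular dynamics. For $\mu=1$, it is also case A in Sprott's list \cite{S} of simple chaotic flows. Since the computations of Posch, Hoover and Vesely \cite{PHV}, it has been accepted that invariant tori and chaotic orbits coexist in \eqref{nose}.

The tori were constructed for large $\nu$ in \cite{LLM}. Much less has been proved about the chaos. The reference \cite{MV} excludes first integrals of Darboux type, but not analytic ones. A horseshoe was located numerically for a variant of \eqref{nose} in \cite{WY}. The horseshoes in \cite{Bu} are obtained by perturbing from a saddle of the underlying Hamiltonian, and the harmonic oscillator has no saddle. In another direction, \cite{SW} and \cite{Kr} describe periodic orbits that bifurcate from heteroclinic cycles at infinity when $\mu$ or $\mu^{-1}$ is an integer. The paper \cite{Kr} ends by proposing to study the emergence of chaos through the geometry at infinity.

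In this paper, we show that the geometry at infinity forces chaos for \emph{every} $\mu>0$. This includes the resonant values, among them $\mu=1$, as well as the nearly integrable regime of \cite{LLM}. We are not aware of an earlier proof without computer assistance for any value of $\mu$.

\subsection{The Nos\'e equations: Further background}
Put $E=\frac12(x^2+y^2+\nu z^2)$ and $s=e^{-E}$. Then
\begin{equation}\label{ident}
\dot E=-z,\qquad \dot s=sz,\qquad (sx)^{\textstyle\cdot}=-sy .
\end{equation}
In particular, the flow is complete. The form
\[
\lambda=s\,(x\,dy-\nu\,dz)
\]
takes the value $s$ on the vector field, and the vector field lies in the kernel of $d\lambda$; this expresses the Hamiltonian structure in \cite{DM}. Transition mappings between transverse sections therefore preserve $d\lambda$, which we call area.

As in \cite{Kr}, we write $\sigma^x=\operatorname{diag}(1,-1,-1)$ and $\sigma^y=\operatorname{diag}(-1,1,-1)$ for the two time-reversing symmetries. Their product $\sigma^z$ is an ordinary symmetry, and we identify points related by $\sigma^z$ when forming transition mappings. We use the sections
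\[
\Sigma=\{z=0\},\qquad \Pi=\{y=0,\ x>0\},\qquad \Pi'=\{x=0,\ y>0\}.
\]
The polar angle $\theta$ of $(x,y)$ satisfies
\begin{equation}\label{angle}
\dot\theta=1+z\sin\theta\cos\theta .
\end{equation}
Orbits off the $z$-axis thus pass the planes $x=0$ and $y=0$ transversally, and in the positive direction. We call these passages \emph{crossings}.

The $z$-axis is itself an orbit. With $z$ as the independent variable, the variational equations along it are
\begin{equation}\label{weber}
\frac{dx}{dz}=\nu(y+xz),\qquad \frac{dy}{dz}=-\nu x .
\end{equation}
This is a Weber equation. In terms of the parabolic cylinder function $D_\nu$, it has the solution
\[
y_*(z)=\nu^{-\nu/2}e^{\nu z^2/4}D_\nu(\sqrt\nu z),\qquad x_*=-\mu y_*' .
\]
We need the following standard facts, see \cite[Ch.~19]{AS}.
\begin{itemize}
\item[(W1)] On each ray with $|\arg z|<\pi/4$, we have $y_*\sim z^\nu$, while linearly independent solutions grow faster than any power.
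\item[(W2)] $x_*(0)y_*(0)=0$ if and only if $\nu\in\mathbb N$. In that case, $y_*$ is a rescaled Hermite polynomial.
\item[(W3)] If $\nu<1$, then $x_*<0$ on $\R$, the only real zero of $y_*$ is negative, and $x_*/y_*\to+\infty$ as $z\to-\infty$.
\end{itemize}

\subsection{Main result}

\begin{theorem}\label{main}
The following holds for every $\mu>0$.
\begin{enumerate}
\item The system \eqref{nose} has a hyperbolic periodic orbit with a transverse homoclinic orbit, and hence a horseshoe. In particular, it has a compact invariant set of positive topological entropy, and it has no nonconstant real-analytic first integral on $\R^3$.
\item There are numbers $E_0<E_1<E_2<\cdots$, tending to infinity, with the following property. For every sequence $(n_i)\in\mathbb N^{\mathbb Z}$, there are a solution and increasing times $t_i$, with $t_i\to\pm\infty$ as $i\to\pm\infty$, such that
\[
E(t_i)<E_0,\qquad E_{n_i-1}<\max_{[t_i,t_{i+1}]}E<E_{n_i}\qquad\text{for all }i\in\mathbb Z .
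\]
If the sequence is periodic, then the solution can be chosen periodic.
\end{enumerate}
\end{theorem}

A solution is called oscillatory if $\liminf E<\limsup E=\infty$. By item (2), bounded and oscillatory behaviour can be prescribed independently in the past and in the future.

\subsection{Overview}
In Section~\ref{sec:return}, we show that the return mapping of $\Pi$ extends to an area-preserving homeomorphism. In Section~\ref{sec:local}, we study the cycle formed by the $z$-axis and a fast connection at infinity, and construct its unstable manifold. One turn around the cycle changes a small distance $d$ from the axis into a distance of order $|\log d|^{-\nu/2}$.

Section~\ref{sec:tower} contains the main new idea, which takes the place of a Melnikov integral. We use the resulting tower of exponentials to show that the unstable manifold is nowhere analytic and nowhere symmetric. The argument is of Liouville type, as is Ushiki's theorem \cite{U} on entire mappings, although our mappings are not entire. The hairs of exponential maps have a similar tower structure, and they were recently shown to be nonanalytic in \cite{CHW}.

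In Section~\ref{sec:cross}, we prove that the unstable manifold crosses the fixed set of a reversing symmetry. Here we use the method of prime ends, due to Cartwright and Littlewood \cite{CL} and Mather \cite{Ma}, see also \cite{OC} and the application to the standard map in \cite{O}. The theorems on invariant branches in \cite{Ma,OC} impose conditions on the fixed points that we cannot verify for \eqref{nose}, so we replace these conditions by analyticity. We prove Theorem~\ref{main} in Section~\ref{sec:proof} and conclude in Section~\ref{sec:concl}. Three technical lemmas are proved in the appendices.

\section{A global return mapping}\label{sec:return}

Consider an orbit in the quadrant $\{x>0,\ y>0\}$. By \eqref{ident}, $sx$ increases in backward time. Since $\dot y=x\ge sx$, the orbit comes from $\Pi$. We use $y$ as the independent variable and put
\[
T=x^2+\nu z^2,\qquad \psi=\arctan(\sqrt\nu z/x).
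\]
A direct calculation gives
\[
yT'=(2\mu-2\sqrt\mu\,\psi')T-2(\mu+y^2).
\]
Since $|\psi|<\pi/2$, integration by parts shows that $|\int_y^{y_1}\psi'(r)r^{-1}dr|\le\pi/y$ for $0<y\le y_1$. Variation of constants therefore gives
\begin{equation}\label{Tformula}
T(y)=e^{O(1/y)}\,y^{2\mu}\Big(T(y_1)y_1^{-2\mu}+2\int_y^{y_1}(\mu+r^2)r^{-2\mu-1}dr\Big),
\end{equation}
where $|O(1/y)|\le 2\pi\sqrt\mu/y$.

If the orbit stays in the quadrant forever, then $y\to\infty$. Indeed, the orbit would otherwise be bounded by \eqref{Tformula}, and its $\omega$-limit set would lie in a plane $y=\text{const}>0$, which contains no orbit. We say that such an orbit \emph{escapes}, and we let $\Lambda\subset\Pi$ be the closed set of initial points of escaping orbits. Letting $y_1\to\infty$ in \eqref{Tformula}, we see that
\[
\Lambda=\emptyset\quad\text{for }\mu\le1 .
\]

\begin{lemma}\label{lem:escape}
Let $\mu>1$. Then $\Lambda$ is locally contained in a Lipschitz curve. Two escaping orbits coincide if the ratio of their functions $T(y)$ tends to $1$ as $y\to\infty$.
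\end{lemma}
\begin{proof}
See Appendix~\ref{app:escape}.
\end{proof}

The flow defines an analytic diffeomorphism $B:\Pi\setminus\Lambda\to\Pi'$. Define an involution $\iota$ of $\Pi$ by $\iota=B^{-1}\sigma^yB$ on $\Pi\setminus\Lambda$ and $\iota=\mathrm{id}$ on $\Lambda$, and put
\[
P=\sigma^x\circ\iota .
\]
By reversibility, $P$ is the return mapping on $\Pi\setminus\Lambda$. Let $\mathcal A_+(p)$ be the integral $\int s\,dt$ along the orbit of $p\in\Pi$ until it leaves the quadrant, and define the action $\mathcal A=\mathcal A_++\mathcal A_+\circ\iota$. Off $\Lambda$, this is the integral of $\lambda$ along the orbit from $p$ to $P(p)$. By Stokes' theorem,
\begin{equation}\label{exact}
P^*\lambda-\lambda=d\mathcal A\quad\text{on }\Pi\setminus\Lambda .
\end{equation}

\begin{proposition}\label{prop:P}
$P$ is a homeomorphism of $\Pi$ which preserves orientation and area. The total area is finite, and $\mathcal A$ is continuous.
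\end{proposition}
\begin{proof}
We show that $\iota$ is continuous at $p\in\Lambda$. Let $p_j\to p$ with $p_j\notin\Lambda$. The orbits of $p_j$ and $\iota p_j$ reach $\Pi'$ with the same values of $y$ and $T$, and this value of $y$ tends to infinity. By \eqref{Tformula}, the ratio of their functions $T(y)$ is $e^{O(1/y)}$, uniformly in $j$. The points where the orbits of $\iota p_j$ meet $y=1$ are therefore bounded. Any limit point lies on an escaping orbit, because $\Pi'$ is transverse to the flow. By Lemma~\ref{lem:escape}, this is the orbit of $p$. Hence $\iota p_j\to p$.

The area form on $\Pi$ is $\nu sx\,dx\wedge dz$, and $\Lambda$ has area zero. Finally, by \eqref{ident}, the part of an orbit with $y\ge\bar y$ contributes at most $\max(sx)/\bar y$ to $\mathcal A_+$. So $\mathcal A_+$ is continuous.
\end{proof}

We identify $\Pi$ with $\R^2$ through $(\log x,z)$, and extend $P$ to the sphere $\Pi\cup\{\infty\}$. Notice that points close to the $z$-axis are then close to $\infty$.

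\section{The heteroclinic cycle at infinity}\label{sec:local}

\subsection{The passage from infinity to the axis}

\begin{lemma}\label{lem:passage}
Fix $M>0$. Consider the solution starting at $(RX_0,y_0,RZ_0)$, where $\mu X_0^2+Z_0^2=1$, $X_0,Z_0\ge0$ and $|y_0|\le M$. Put $c=\sqrt\nu\arccos Z_0$. The following holds uniformly as $R\to\infty$.
\begin{enumerate}
\item On an initial open time interval of length $o(1)$, we have $z>0$ and $\mu x^2+z^2\sim R^2$, and $y$ is $o(1)$-close to $[y_0,y_0+c]$. At the end of this interval, $z\sim R$.
\item Subsequently $x=o(1)$, and $z$ decreases to $0$. On this part, $R^\nu(x,y)$ is $O((1+z)^\nu)$ and converges to $(y_0+c)(x_*,y_*)$, locally uniformly in $z$. Moreover, $(R/z)^\nu y=y_0+c+O(z^{-2})+o(1)$ for $z\ge1$.
\item The end point $\mathcal T\in\Sigma$ extends holomorphically to complex $y_0$ and $R$ with $|y_0|\le M$, $|\arg R|\le1/10$ and $|R|$ large. On this domain,
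\[
R^\nu\mathcal T=(y_0+c)(x_*(0),y_*(0))+o(1).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
See Appendix~\ref{app:passage}.
\end{proof}

The number of crossings during this passage is bounded. Indeed, $x$ is large on the first part as long as $z\le2$. While $z>2$, the angle cannot increase through $x=-y$, by \eqref{angle}. The remaining part has bounded duration.

Now take $Z_0=0$, so that $c=\pi\sqrt\nu/2$. We call the initial point a \emph{turning point} and write it as $(\sqrt{2\rho},y_0,0)$, where $\rho=\nu R^2/2$.

\begin{lemma}\label{lem:h}
There are coordinates $(\xi,\eta)$ on $\Sigma$, which are constant multiples of $x$ and $y$ in some order, such that the following holds for every $M>0$. For $|\arg\rho|\le1/10$, $|\rho|$ large and $|\xi|\le M|\rho|^{-\nu/2}$, there are holomorphic functions $Y$ and $h$, real for real arguments, with $\mathcal T(\rho,Y(\rho,\xi))=(\xi,h(\rho,\xi))$ and
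\begin{align}
Y&=-c+2c\rho^{\nu/2}\xi+o(1),\label{Y}\\
\partial_\rho h&=(\kappa_0+o(1))\,\rho^{(1+\nu)/2}e^{-\rho-Y^2/2},\label{hrho}\\
h&=b(\rho)\big(1+O(\rho^{\nu/2}\xi)\big)+\xi^m\big(1+O(\xi)\big).\label{h}
\end{align}
Here $b(\rho)=(\kappa_1+o(1))\rho^{(1+\nu)/2}e^{-\rho}$, the real constants $\kappa_0,\kappa_1$ are nonzero, and
\[
m=\begin{cases}1&\nu\notin\mathbb N,\\ 3&\nu\in\mathbb N.\end{cases}
\]
\end{lemma}
\begin{proof}
Let $\xi$ be a multiple of $x$ or $y$ that does not vanish at $(x_*(0),y_*(0))$. After scaling $\xi$, Lemma~\ref{lem:passage} and Rouch\'e's theorem give $Y$, $h$ and \eqref{Y}. The area form on $\Sigma$ is $s(1-x^2)\,dx\wedge dy$. Its invariance gives
\[
e^{-\rho-Y^2/2}\,\frac{1-2\rho}{\sqrt{2\rho}}\,\partial_\xi Y=(\text{const}+o(1))\,\partial_\rho h,
\]
with a nonzero constant. This is \eqref{hrho}. The formula for $b(\rho):=h(\rho,0)$ follows by integration from infinity.

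By Cauchy's estimates, $\partial_\xi^j\partial_\rho h=O(\rho^{j\nu/2}b)$. Integrating in $\rho$, we find that each $\partial_\xi^jh$ is bounded, and that $\partial_\xi^jh(\rho,0)/j!=h_j+O(\rho^{j\nu/2}b)$ for some constants $h_j$. So \eqref{h} follows from Taylor's formula and a scaling of $\eta$, once we know that $h_m$ is the first nonzero coefficient. For $\nu\notin\mathbb N$, this holds by (W2).

Let $\nu\in\mathbb N$, and consider real solutions with $y_0=0$. On the second part of the passage, put $\Omega=e^{-\nu z^2/2}(xy_*-yx_*)$. By (W2), $\Omega(0)$ is a nonzero multiple of $\eta$. We compute
\[
\frac{d\Omega}{dz}=e^{-\nu z^2/2}\frac{\nu x^2}{1-x^2}\,(xx_*+yy_*+zxy_*).
\]
Since $\Omega$ is exponentially small at $z\sim R$, dominated convergence gives
\[
R^{3\nu}\Omega(0)\to-\mu c^3\int_0^\infty e^{-\nu z^2/2}x_*^2\,\big(y_*'^2-y_*y_*''\big)\,dz .
\]
The polynomial $y_*$ has only real and simple zeros, so $y_*'^2-y_*y_*''>0$. Hence $\eta/\xi^3$ has a nonzero limit, which shows that $h_1=h_2=0\ne h_3$.
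\end{proof}

The last integral is a third order Melnikov integral of the kind studied in \cite{Kr}.

\subsection{A local mapping and its unstable manifold}
Let $\phi(\rho,\xi)$ be the $\xi$-coordinate of $\mathcal T(\rho,-Y(\rho,\xi))$. By \eqref{Y},
\begin{equation}\label{phi}
\phi(\rho,\xi)=\rho^{-\nu/2}(1+o(1))-\xi .
\end{equation}
The reversing symmetries act on $\Sigma$ as $(\xi,\eta)\mapsto\pm(\xi,-\eta)$. The forward orbit of $(\xi,-h(\rho,\xi))$ therefore meets $\Sigma$ first in the turning point with $y_0=-Y$, up to $\sigma^z$. It then returns to $\Sigma$ near the origin, according to the rule
\begin{equation}\label{rule}
\pm\big(\xi,-h(\rho,\xi)\big)\longmapsto\pm\big(\phi,h(\rho,\phi)\big),\qquad\phi=\phi(\rho,\xi).
\end{equation}

Let $Q=\{\xi>0,\ \eta>0\}$, and choose $\tau=\pm1$ so that $\tau b<0$. For small $p=(\xi,\eta)\in\overline Q\setminus\{0\}$, consider the equation $\eta+\tau h(\rho,\tau\xi)=0$. Since $m$ is odd, it reads
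\begin{equation}\label{match}
\eta+\xi^m(1+O(\xi))=-\tau b(\rho)\big(1+O(\rho^{\nu/2}\xi)\big).
\end{equation}
By \eqref{hrho}, it has a unique solution with $\rho\sim-\log(\eta+\xi^m)$. We define
\[
F(p)=\big(\phi,h(\rho,\phi)\big)\in Q,\qquad \phi=\phi(\rho,\tau\xi).
\]
Thus the orbit of $p$ next meets $\Sigma$ in a turning point with $y_0=c+o(1)$, and then in $\pm F(p)$. The norm $|F(p)|$ is of order $|\log|p||^{-\nu/2}$, so
\begin{equation}\label{expand}
F(p)\to0\quad\text{and}\quad |F(p)|/|p|\to\infty\quad\text{as }p\to0 .
\end{equation}
We have $xy>0$ at the turning point, and $xy<0$ at a later time by Lemma~\ref{lem:passage}. Hence, for $p\in Q$, the orbit from $p$ to $\pm F(p)$ crosses $y=0$ a positive number $k$ of times. By transversality, $k$ does not depend on $p$.

On $Q$, we use the coordinates $(u,v)$ defined by $\xi=e^{-u}$ and $\eta=v\xi^m$.

\begin{lemma}\label{lem:F}
As $u\to+\infty$, we have $F(u,1)=(\frac\nu2\log u+O(1),1+o(1))$. For every $L>0$ and all large $u$, $F(u+\zeta,v)$ extends holomorphically to $|\zeta|\le L$, $|v-1|\le3/4$, and
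\begin{equation}\label{limit}
\frac{2u}{\nu}\big(F(u+\zeta,v)-F(u,1)\big)\to\Big(\zeta-\frac1m\log\frac{1+v}2,\ 0\Big)
\end{equation}
uniformly on this set.
\end{lemma}
\begin{proof}
Let $\rho_0\sim mu$ solve \eqref{match} at $(u,1)$. We have $b(\rho_0+\omega)/b(\rho_0)\to e^{-\omega}$, locally uniformly for $\omega\in\mathbb C$. By Rouch\'e's theorem, the solution of \eqref{match} therefore continues holomorphically as
\[
\rho=\rho_0+m\zeta-\log\tfrac{1+v}2+o(1).
\]
By \eqref{h} and \eqref{phi}, the image point has the coordinates $\frac\nu2\log\rho+f_1(\rho,\xi)$ and $1+f_2(\rho,\xi)$. Here $f_1$ and $f_2$ are holomorphic and $o(1)$ for $|\rho-\rho_0|\le\rho_0/20$, $|\xi|\le e^{-u/2}$. By Cauchy's estimates, they change by $o(1/u)$ when $\rho=\rho_0+O(1)$ and $\xi=O(e^{-u})$.
\end{proof}

Consider the half-strip $u\ge u_*$, $|v-1|\le1/2$, with $u_*$ large. By \eqref{limit},
\begin{equation}\label{DF}
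DF=\frac\nu{2u}\left[\begin{pmatrix}1&-\frac1{m(1+v)}\\0&0\end{pmatrix}+o(1)\right]
\end{equation}
on a complex neighbourhood of the half-strip of fixed width. Hence $F$ is a strong contraction in these coordinates. Moreover, $DF$ maps the real or complex cone $|\delta v|\le|\delta u|/2$ into itself and contracts slopes within it. The graph transform is therefore a contraction on graphs over $[u_*,\infty)$ with Lipschitz constant $1/2$. Its fixed point is a graph $\Wl$, which is $C^1$ by the fibre contraction theorem. It satisfies $F(\Wl)\cap\{u\ge u_*\}=\Wl$, and $v\to1$ along it.

We write $F^{-1}$ for the inverse on $\Wl$. Each point of $\Wl$ is the image of a turning point, and so has the form
\begin{equation}\label{varrho}
\eta=h(\varrho,\xi),\qquad \varrho=(1+o(1))\,e^{2\mu u},
\end{equation}
where $\varrho$ is continuous on $\Wl$.

A \emph{regular arc} is the image of an arc of $\Wl$ under a transition mapping of the forward flow, from $\Sigma$ to $\Pi$ or $\Pi'$. In particular, the first crossings of $y=0$ after the points of $\Wl$ form a regular arc in $\Pi$. We extend this arc by $G:=P^k$ and obtain an injective curve
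\[
W:\R\to\Pi,\qquad G(W(a))=W(a+1).
\]
By \eqref{angle}, a point of $\Sigma$ near the origin crosses $y=0$ within time $\pi/2$: forwards if $xy<0$, and backwards if $xy>0$. This crossing is close to the axis. Since $P^{\pm1}$ are continuous at $\infty$, it follows that $W(a)\to\infty$ as $a\to-\infty$.

\section{The unstable manifold is nowhere analytic}\label{sec:tower}

\begin{proposition}\label{prop:tower}
Suppose that a regular arc is written, in local real-analytic coordinates, as the graph of a $C^1$ function $g(a)$ near $a=0$. Then there is no neighbourhood of $0$ on which $g$ is analytic, and none on which $g$ is even.
\end{proposition}

The reason is that a regular arc can be approximated by long holomorphic discs, with an error that we know precisely.

\begin{lemma}\label{lem:discs}
Let $p$ be an interior point of a short regular arc $\Gamma$. There are numbers $r_n\to0^+$ and $N_n\to\infty$, a tangent vector $\mathbf t\ne0$ of $\Gamma$ at $p$, and holomorphic mappings $\chi_n$ into $\mathbb C^2$, defined on discs exhausting $\mathbb C$ and real on $\R$, such that
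\begin{align}
r_n^{-1}(\chi_n(\zeta)-p)&\to\zeta\,\mathbf t&&\text{locally uniformly on }\mathbb C,\label{disc1}\\
N_n^{-1}\log\operatorname{dist}(\chi_n(\zeta),\Gamma)&\to-e^{2\mu\zeta}&&\text{locally uniformly on }\R.\label{disc2}
\end{align}
\end{lemma}

We first deduce the proposition from the lemma.

\begin{proof}[Proof of Proposition~\ref{prop:tower}]
The properties \eqref{disc1} and \eqref{disc2} are preserved by local analytic diffeomorphisms. After a linear change of $a$, we may assume that the first component of $\mathbf t$ is $1$. Fix $L>3$. For large $n$, the image of $\chi_n$ contains the graph of a holomorphic function $g_n=g(0)+o(1)$ on $|a|\le Lr_n$, and
\[
N_n^{-1}\log|g(r_n\zeta)-g_n(r_n\zeta)|\to-e^{2\mu\zeta}\quad\text{uniformly on }[-3,3].
\]
If $g$ is analytic, put $f_n(\zeta)=g(r_n\zeta)-g_n(r_n\zeta)$. If $g$ is even, put
\[
f_n(\zeta)=g_n(-r_n\zeta)-g_n(r_n\zeta),
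\]
which equals $(g-g_n)(r_n\zeta)-(g-g_n)(-r_n\zeta)$ for real $\zeta$. Here the first term dominates when $\zeta<0$.

In both cases, $f_n$ is holomorphic with $|f_n|\le1$ on $|\zeta|\le L$, and $N_n^{-1}\log|f_n|\to-e^{2\mu\zeta}$ uniformly on $[-3,-1]$. Let $\omega_L$ be the harmonic measure of $[-2,-1]$, seen from $-3$, in the disc $|\zeta|<L$ slit along this interval. The two-constants theorem gives
\[
\log|f_n(-3)|\le\omega_L\max_{[-2,-1]}\log|f_n| ,
\]
and hence $e^{-6\mu}\ge\omega_Le^{-4\mu}$. But $\omega_L\to1$ as $L\to\infty$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:discs}]
Transition mappings are analytic, so it suffices to consider an interior point $p$ of $\Wl$, in the coordinates $(u,v)$. Let $u_n$ be the $u$-coordinate of $p_n=F^{-n}(p)$, and put $N_n=e^{2\mu u_n}$. Fix $L>0$, put $\bar\rho=2e^{2\mu L}N_n$, and define the disc $d_n$ by
\[
\xi=e^{-u_n-\zeta},\qquad \eta=h(\bar\rho,\xi),\qquad|\zeta|\le L .
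\]
Lemma~\ref{lem:h} applies with an $M$ that only depends on $L$, and it gives $d_n(\zeta)=(u_n+\zeta,1+o(1))$. For real $\zeta$, we integrate \eqref{hrho} from $\varrho$ to $\bar\rho$. By \eqref{varrho}, we obtain
\begin{equation}\label{dist}
\log\operatorname{dist}(d_n(\zeta),\Wl)=-N_n\big(e^{2\mu\zeta}+o(1)\big).
\end{equation}

By Lemma~\ref{lem:F}, $F\circ d_n$ is defined for large $n$, and it is $o(1)$-close to $p_{n-1}$. Since $F$ is a contraction, $\chi_n:=F^n\circ d_n$ is defined as well. By \eqref{limit} for the first step, and by \eqref{DF} for the others, distinct points of the disc always have images with $\delta u\ne0$ and $|\delta v|\le|\delta u|/2$. The $u$-component of $\chi_n$ is therefore univalent, and the slope $dv/du$ is bounded by $1/2$. Let $r_n>0$ be the derivative of the $u$-component at $\zeta=0$. Since $\sum_{j\le n}u_j=O(u_n)$, we have $e^{-Cu_n}\le r_n\to0$.

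The mapping $F^n$ has bounded first and second derivatives near the real points of $d_n$. It preserves area, and the area element is comparable to $e^{-(m+1)u}du\,dv$. The modulus of its Jacobian is thus at least $e^{-Cu_n}$. Consequently, after increasing $C$, $F^n$ is invertible on balls of radius $e^{-Cu_n}$, with an $e^{Cu_n}$-Lipschitz inverse. The same Lipschitz bound holds for $F^{-n}$ along $\Wl$. Since $u_n=O(\log N_n)$, the estimate \eqref{dist} also holds for $\chi_n$. In particular, the distances involved are $o(r_n)$, and $\chi_n(0)=p+o(r_n)$.

Finally, let $L=L_n\to\infty$ sufficiently slowly. By Koebe's distortion theorem, the $u$-component of $(\chi_n-p)/r_n$ tends to $\zeta$. By Cauchy's estimates, the slope is constant up to $o(1)$ on compact sets. By \eqref{dist}, this constant tends to the slope of $\Wl$ at $p$. This proves \eqref{disc1}.
\end{proof}

\section{Symmetric homoclinic orbits}\label{sec:cross}

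\begin{proposition}\label{prop:cross}
There is a regular arc on which $z$ takes both signs.
\end{proposition}

\emph{Throughout this section, we assume that the proposition is false.} We will show that $W$ must then approach a fixed point of $G$, and that this is incompatible with Proposition~\ref{prop:tower}.

\subsection{The curve $W$ does not return to infinity}

\begin{lemma}\label{lem:mu>1}
If $\mu>1$, then $k=1$ and $W\subset\{z\le0\}\setminus\Lambda$. Hence, for every $\mu$, all compact arcs of $W$ are regular.
\end{lemma}
\begin{proof}
Let $p\in\Wl$ be close to the origin. On bounded $z$-intervals, its orbit follows a multiple of $(x_*,y_*)$. By (W3), it crosses $y=0$ once, with $z<0$, and then reaches the cone $0<y/x<1$ with $z<-2$. By \eqref{angle}, it stays in this cone as long as $z<-2$. After that, $|x|$ is large until the turning point, so there is no further crossing. From the turning point to $\pm F(p)$, we have $y\ne0$ by Lemma~\ref{lem:passage}. Thus $k=1$, and $z<0$ on the initial part of $W$.

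Suppose that $a$ is the first parameter with $W(a)\in\Lambda$. Then $W$ is regular on $(-\infty,a+1)$, so $z\le0$ on $W((-\infty,a+1])$ by assumption. But $W(a+1)=\sigma^xW(a)$. Hence $W(a+1)=W(a)$, which contradicts injectivity.
\end{proof}

\begin{lemma}\label{lem:compact}
$W([0,\infty))$ is relatively compact in $\Pi$.
\end{lemma}
\begin{proof}
Let $\mathcal W$ be the union of all orbits through $\pm\Wl$.

\textbf{Step (a).} \emph{Points $p\in\mathcal W\cap\Sigma$ near the origin belong to $\pm\overline Q$.} If $xy<0$ at $p$, then the next crossing is at $y=0$, close to the axis, and has $z<0$. By reversibility, if $xy>0$, then the previous crossing is at $y=0$ and has $z>0$. For $\mu>1$, the second case is excluded by Lemma~\ref{lem:mu>1}, and $\pm Q=\{xy<0\}$ by (W3).

Let $\mu\le1$, and suppose that $x,y>0$ at $p$. The function $f=-\dot x=y+xz$ satisfies
\[
\dot f=-zf+x(1-\mu+\mu x^2).
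\]
So $x$ decreases until the next crossing, which therefore has $z<0$. By reversibility, it follows whenever $xy\neq0$ that $z>0$ at the crossing before $p$, and that $z<0$ at the crossing after $p$. By assumption, the sign of $z$ at the $j$th crossing after a point of $\Wl$ cannot be reversed by moving this point along $\Wl$. For points sufficiently close to the origin, the orbit is described by $F$, and $z$ only changes from positive to negative over $\pm Q$. Hence $p\in\pm Q$.

\textbf{Step (b).} \emph{If a point of $\Pi$ tends to $\infty$, then its orbit meets $\Sigma$ at a point tending to the origin, within a bounded number of crossings forwards or backwards.} By reversibility, we may assume that $z\ge0$. If $\mu x^2+z^2\to\infty$, this is Lemma~\ref{lem:passage}. If $z$ is bounded and $x\to0$, it follows by continuity from the flow on the axis.

\textbf{Step (c).} \emph{Points $p_0\in\mathcal W\cap\overline Q$ near the origin belong to $\Wl$.} A crossing of $y=0$ next to $p_0$ is close to $\infty$, and so is its image under any fixed power of $P^{-1}$. By steps (a) and (b), the orbit has met $\pm\overline Q$ near the origin at an earlier point, a bounded number of crossings before $p_0$. From that point until beyond $p_0$, the orbit is described by iterates of $F$, because of \eqref{expand} and $k\ge1$. Thus $p_0=F(p_1)$, where $p_1\in\mathcal W\cap\overline Q$ and $|p_1|<|p_0|$. Repeating the argument, we get $p_0=F^n(p_n)$. By the definition of $\mathcal W$, we have $p_n\in\Wl$ for large $n$. Hence $p_0\in\Wl$.

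Together, the three steps show that $W(a)$ can only tend to $\infty$ when $a\to-\infty$.
\end{proof}

\subsection{A fixed prime end}
The limit set of $W(a)$ as $a\to\infty$ is a compact invariant subset of $\Pi$. It is disjoint from $W$, since backward orbits in $W$ tend to $\infty$. Let $K$ be the closure of $W$ in the sphere. Then $K$ is an invariant continuum which, near each point of $W\cup\{\infty\}$, is a single arc. Both sides of $W$ are therefore adjacent to the same component $U$ of the complement of $K$. This component is invariant and simply connected.

We use the prime end compactification of $U$, see \cite[Ch.~2]{P}. The two sides of $W$ give two invariant open arcs of prime ends, with a common end point $\mathfrak e_\infty$ at $\infty$. The other end point $\mathfrak e$ of one of these arcs is a fixed prime end. By the length--area lemma, there are crosscuts $\alpha_j$ of $U$ that surround $\mathfrak e$, shrink to $\mathfrak e$, and have lengths tending to zero. Each $\alpha_j$ has an end point $w_j\in W$ on the chosen side of $W$. After passing to a subsequence, $\alpha_j$ tends to a point $q\in K\cap\Pi$.

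For a crosscut $\beta$ that does not end at $\infty$, let $V(\beta)$ be the union of $\beta$ and the side of $\beta$ away from $\mathfrak e_\infty$. We call an open arc \emph{free} if it is disjoint from its image under some $G^i$, $i\ge1$. If $\beta$ is a free crosscut, then $V(\beta)$ and $G^i(V(\beta))$ are disjoint or strictly nested. The second case contradicts the preservation of area; this is the observation of \cite{CL}. Since $\mathfrak e$ is fixed, we conclude:
\begin{equation}\label{CL}
\text{$\alpha_j$ meets all its images, and $\alpha_j\not\subset V(\beta)$ for every free crosscut $\beta$.}
\end{equation}
In particular, $G(q)=q$.

\begin{lemma}\label{lem:action}
$q\notin\Lambda$.
\end{lemma}
\begin{proof}
We may assume that $\mu>1$, so that $G=P$. For $w,w'\in W$, write $W[w,w']$ for the arc of $W$ from $w$ to $w'$. The form $\lambda$ is closed on the invariant cylinder $\mathcal W/\sigma^z$. Hence $\mathcal A(w)-\int_{W[w,Pw]}\lambda$ is independent of $w$. It equals the integral of $\lambda$ along the orbit from $p\in\Wl$ to $F(p)$, closed up by an arc of $\Wl$. Letting $p\to0$ and using Lemma~\ref{lem:passage}, we find
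\begin{equation}\label{const}
\mathcal A(w)-\int_{W[w,Pw]}\lambda=\nu\int_\R e^{-\nu z^2/2}dz=\sqrt{2\pi\nu}.
\end{equation}

By Lemma~\ref{lem:escape}, we can perturb $\alpha_j$ so that its intersection with $\Lambda$ is locally finite. Follow $P(\alpha_j)$ from $Pw_j$ until it first meets $\alpha_j$, and then follow $\alpha_j$ back to $w_j$. Together with $W[w_j,Pw_j]$, this gives a Jordan curve. It bounds a subdomain of $U$ that shrinks to $\mathfrak e$, so the enclosed area tends to zero. The integral of $\lambda$ over the piece of $\alpha_j$ tends to zero. So does the integral over the piece of $P(\alpha_j)$, by \eqref{exact} and the continuity of $\mathcal A$. This last integral may be improper at finitely many points, but it converges, and Green's formula remains valid, as one sees by bypassing these points along small circles. Hence $\int_{W[w_j,Pw_j]}\lambda\to0$, and \eqref{const} gives $\mathcal A(q)=\sqrt{2\pi\nu}$.

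Suppose that $q\in\Lambda$. Then $q=\sigma^xq$, so the orbit of $q$ is symmetric, $E\to\infty$ in both directions, and $A:=\mathcal A(q)=\int_\R s\,dt$. Put $I=\nu\int sz^2dt$. Integrating $(sz)^{\textstyle\cdot}=sz^2+\mu s(x^2-1)$ and $(sxy)^{\textstyle\cdot}=s(x^2-y^2)$, we get $\int sx^2=\int sy^2=A-I$. Therefore
\[
\int s\log s\,dt=-\int sE\,dt=\frac I2-A .
\]
The logarithmic Sobolev inequality \cite[Theorem 8.14]{LL} states that
\[
\int s\log s\,dt+A\Big(1+\log\frac{\sqrt{2\pi\nu}}A\Big)\le\frac\nu2\int\frac{\dot s^2}s\,dt=\frac I2,
\]
with equality only if $s$ is a multiple of a translate of $e^{-\mu t^2/2}$. Since $A=\sqrt{2\pi\nu}$, we do have equality. Hence $\dot z\equiv-\mu$ and $x\equiv0$, which is impossible for $q\in\Pi$.
\end{proof}

Thus $G$ is analytic near $q$. It is not the identity there, since $\Pi\setminus\Lambda$ is connected. Let $\tilde G$ be the lift of $G$, to the universal cover of $\Pi\setminus\{q\}$, that preserves each lift of $U$. It also preserves each lift of $W$. The first part of the next lemma is a version of the main result of \cite{OC}.

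\begin{lemma}\label{lem:lift}
The eigenvalues of $DG(q)$ are positive. Near $q$, the lift $\tilde G$ changes the polar angle about $q$ by less than $\pi$.
\end{lemma}
\begin{proof}
A small circle about $q$ separates $\alpha_j$ from $\infty$ when $j$ is large. It therefore contains a crosscut $\beta$ with $\alpha_j\subset V(\beta)$. By \eqref{CL}, $\beta$ meets $G^i(\beta)$ for every $i$. The same holds for its lifts, since $U$ is simply connected. So $\tilde G^i$ changes the angle of some point of the circle by at most $2\pi$. Letting the radius tend to zero, we see that the corresponding lift of the action of $DG(q)$ on rays has translation number zero. It therefore fixes some ray, and also the opposite ray. Since $\det DG(q)=1$, both claims follow.
\end{proof}

\subsection{Completing the proof of Proposition~\ref{prop:cross}}
We use the following description of an analytic fixed point, which need not be isolated. For isolated fixed points, compare \cite{DRR}.

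\begin{lemma}\label{lem:sectors}
Let $G\ne\mathrm{id}$ be a real-analytic germ at a fixed point $q$, which preserves an analytic area form and has positive eigenvalues. There is a finite, possibly empty, family of disjoint locally invariant arcs issuing from $q$, called separatrices. They are analytic away from $q$ and have tangents at $q$. Each of them either consists of fixed points, or is attracted monotonically to $q$ under $G$ or $G^{-1}$. Moreover, the following holds for every neighbourhood $\mathcal N$ of $q$ and every sequence $w_j\to q$ with $w_j\neq q$, after passing to a subsequence.
\begin{enumerate}
\item If there are separatrices, then there are at least two. Suppose that all $w_j$ lie in the open sector $S$ between two consecutive ones. Then $w_j$ lies on an orbit segment in $S\cap\mathcal N$ whose end points converge to points other than $q$, one on each of these separatrices. Each end point is joined to its separatrix by a free arc in $S$, of length tending to zero. If one of these separatrices consists of fixed points, then the orbits accumulate on all its points near $q$.
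\item If there are no separatrices, then for large $j$ the orbit of $w_j$ contains a segment in $\mathcal N$ whose polygonal path makes at least a prescribed number of turns around $q$. Its end points are joined to $q$ by free algebraic arcs of bounded degree, which are disjoint or nested.
\end{enumerate}
\end{lemma}
\begin{proof}
See Appendix~\ref{app:sectors}.
\end{proof}

We first recall an argument of Mather \cite{Ma}: \emph{a separatrix without fixed points that meets $K$ is contained in $K$.} Otherwise, it contains a crosscut of some component $U_1$ of the complement of $K$, with pairwise disjoint iterates. Since the area is finite, $U_1$ is periodic. Infinitely many iterates are therefore disjoint crosscuts of $U_1$, and their smaller sides have the same area. These sides cannot be nested, and no two of them can cover $U_1$. So they are pairwise disjoint, which contradicts the finiteness of the area.

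It follows that $W$ meets no separatrix. Indeed, $W$ contains no fixed point. If it met a separatrix without fixed points, then it would contain an analytic arc, because $K$ coincides with $W$ near each point of $W$. This is excluded by Proposition~\ref{prop:tower}.

Next, we construct free arcs $\beta^\pm$, disjoint or nested and with end points in $K$, and a closed curve $\mathcal C$ in $\Pi$, such that
\begin{equation}\label{wind}
\begin{gathered}
\mathcal C\subset K\cup\beta^-\cup\beta^+,\ \text{and for some $j$ the winding number}\\
\text{of $\mathcal C$ is nonzero about every point of $\alpha_j\setminus\mathcal C$.}
\end{gathered}
\end{equation}

Suppose first that there are separatrices. We may assume that all the end points $w_j$ of $\alpha_j$ lie in one open sector $S$. By Lemma~\ref{lem:sectors} and Mather's argument, $K$ contains the two separatrices of $S$ near $q$. Hence $\alpha_j\subset S$ for large $j$. Take $\mathcal N$ small, and fix one of the orbit segments, with end points $w^\pm\in W$ and short free arcs $\beta^\pm$. Let $\mathcal C$ consist of $W[w^-,w^+]$, the arcs $\beta^\pm$, and the pieces of the separatrices from $\beta^\pm$ to $q$. By Lemma~\ref{lem:lift}, $\tilde G$ preserves the lifts of $S$ as well as those of $W$. So $W[w^-,w^+]$ is homotopic in $\Pi\setminus\{q\}$ to an arc in $S$. Thus $\mathcal C$ has winding number $\pm1$ about all points of $S$ sufficiently close to $q$, and \eqref{wind} holds.

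Suppose next that there are no separatrices. Fix an orbit segment as in item (2), with end points $w^\pm$ and free arcs $\beta^\pm$. Let $\mathcal C$ consist of $W[w^-,w^+]$, the arcs $\beta^\pm$ and the point $q$. By Lemma~\ref{lem:lift}, $W[w^-,w^+]$ turns around $q$ as often as the polygonal path does. An algebraic arc of bounded degree sweeps out a bounded angle about any point not on it. So \eqref{wind} holds if the number of turns is chosen large enough.

Finally, let $U_0$ be the component of $U\setminus(\beta^-\cup\beta^+)$ adjacent to $\mathfrak e_\infty$. The winding number of $\mathcal C$ vanishes on $U_0$. By \eqref{wind}, $\alpha_j$ lies in a component of $U\setminus U_0$. Each such component has the form $V(\beta)$, where $\beta$ is a crosscut contained in $\beta^-$ or $\beta^+$. This contradicts \eqref{CL}, and Proposition~\ref{prop:cross} is proved. \qed

\section{Symbolic dynamics: Proof of Theorem~\ref{main}}\label{sec:proof}

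For a hyperbolic periodic orbit, a topological crossing of the invariant manifolds implies positive entropy \cite{BW}. Our cycle lies at infinity, so we give a direct argument.

\textbf{Step (a): A crossing.} Take the regular arc of Proposition~\ref{prop:cross}. Let $\sigma$ be the reversing symmetry that preserves the half-plane containing it; this acts by $z\mapsto-z$. By Proposition~\ref{prop:tower}, the arc contains no segment of $z=0$. It therefore has a point in the closure of both its part with $z>0$ and its part with $z<0$. We claim that there are arbitrarily short subarcs $\gamma:J\to\R^2$ near this point for which
\[
\Delta(a',a)=\gamma(a')-\sigma\gamma(a)
\]
has no zero on $\partial(J^2)$ and has Brouwer degree $\pm1$.

If the arc is transverse to $z=0$ at the point, write $\gamma(a)=(g(a),a)$. By Proposition~\ref{prop:tower}, we can take $J=[-\epsilon,\epsilon]$ with $g(\epsilon)\ne g(-\epsilon)$. Then $\Delta=(g(a')-g(a),\,a'+a)$. If the arc is tangent, write $\gamma(a)=(a,g(a))$, and choose $J$ so that $g$ has opposite signs at its ends. Then $\Delta=(a'-a,\,g(a')+g(a))$. In both cases, the linear component vanishes on $\partial(J^2)$ only at two opposite corners, where the other component has opposite signs. This proves the claim.

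Let $p(a)\in\Wl$ be the point that is mapped to $\gamma(a)$. We take $J$ so short that $p(J)$ is disjoint from $F^{-1}(p(J))$.

\textbf{Step (b): Orbit segments near the cycle.} For $a,a'\in J$ and large $n$, put
\[
\rho=\varrho(F^{-n}p(a)),\qquad \rho'=\varrho(F^{-n}p(a')),\qquad \xi_0=-\Big(\frac{b(\rho)+b(\rho')}2\Big)^{1/m}.
\]
By \eqref{match}, $|\xi_0|$ is at most a constant times the largest value of $\xi$ on $F^{-n-1}p(J)$. By \eqref{varrho}, $\rho^{-\nu/2}$ and $\rho'^{-\nu/2}$ are comparable to values of $\xi$ on $F^{-n}p(J)$. The gap in $u$ between these two arcs tends to infinity, by \eqref{DF}. Hence $\xi_0\max(\rho,\rho')^{\nu/2}\to0$ uniformly. By \eqref{h} and Rouch\'e's theorem, the equation
\[
h(\rho,\xi)+h(\rho',\xi)=0
\]
has a unique solution $\xi=\xi_0(1+o(1))$. It is real, continuous and symmetric in $(a,a')$.

Consider the orbit through $(\xi,h(\rho,\xi))=(\xi,-h(\rho',\xi))$. By \eqref{rule}, it returns to a point that is $o(1)$-close to $F^{-n}p(a')$ in the coordinates $(u,v)$. We apply the contraction $F^n$, and then the fixed transition mapping that takes $p(J)$ to $\gamma(J)$. This gives a point $\Psi_n(a,a')$ on the orbit, continuous in $(a,a')$, with
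\[
\Psi_n(a,a')\to\gamma(a')\quad\text{uniformly as }n\to\infty .
\]
Reversing the orbit interchanges $a$ and $a'$. So we have an orbit segment from $\sigma\Psi_n(a',a)$ to $\Psi_n(a,a')$, which we call a segment of type $n$. The maxima of $E$ on the segments of type $n$ form a compact interval, and these intervals tend to infinity with $n$.

\textbf{Step (c): Joining the segments.} Let $(n_i)$ be a sequence of sufficiently large integers. Segments of these types, with parameters $(a_i,a_i')$, join up to an orbit if
\begin{equation}\label{join}
\Psi_{n_i}(a_i,a_i')-\sigma\Psi_{n_{i+1}}(a_{i+1}',a_{i+1})=0\quad\text{for all }i .
\end{equation}
The left hand side differs from $\Delta(a_i',a_{i+1})$ by less than $\min_{\partial(J^2)}|\Delta|$. If $(n_i)$ has period $l$, then the periodic version of \eqref{join} is a system on $(J^2)^l$. It is homotopic, without zeros on the boundary, to a product of $l$ copies of $\Delta$. It therefore has a solution, which gives a periodic orbit. For a general sequence, we solve \eqref{join} by periodic approximation and compactness.

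Choose $E_0$ larger than $E$ at the end points of all segments. Then choose a subsequence of types for which the intervals of maxima are disjoint, increasing and above $E_0$. After relabelling the types, this proves item (2).

\textbf{Step (d): Entropy.} By transversality, the number $l_n$ of returns to the half-plane along a segment depends only on its type $n$. Consider the two words consisting of $l_2$ segments of type $1$, and of $l_1$ segments of type $2$. Take all solutions of \eqref{join} for all bi-infinite concatenations of these words. The points at which the words are joined form a compact set, which is invariant under the $l_1l_2$th return mapping. Reading off the maximum of $E$ along each word gives a continuous factor mapping from this set onto the full shift on two symbols. The return times are bounded, so the flow has a compact invariant set of positive topological entropy.

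By Katok's theorem \cite{Ka}, see \cite{LY} for flows, a smooth three-dimensional flow without equilibria that has such a set also has a hyperbolic periodic orbit with a transverse homoclinic orbit. This in turn excludes analytic first integrals, see \cite[Ch.~III]{Mo}. Item (1) follows. \qed

\section{Conclusion}\label{sec:concl}

We have shown that the Nos\'e equations are chaotic for every thermostat mass. The resonances $\mu^{-1}\in\mathbb N$ change the number of rotations near the cycle at infinity, but chaos is not tied to them. Its source is the logarithmic passage around the cycle, which makes the unstable manifold too irregular to take part in a saddle connection.

Our proof gives no lower bound on the entropy, and it does not show that the chaotic orbits fill a set of positive measure. It would also be interesting to apply the argument of Section~\ref{sec:tower} to the Falkner--Skan equation, which has a similar cycle at infinity, see \cite{Kr}. Section~\ref{sec:cross} relies on finite area, and would there have to be replaced.

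\appendix

\section{Escaping orbits: Proof of Lemma~\ref{lem:escape}}\label{app:escape}

By \eqref{Tformula}, an escaping orbit satisfies $T=O(y^{2\mu})$, and $T\ge c_0y^2$ for $y\ge1$, where $c_0>0$ is independent of the orbit. In this appendix, we put $\ell=\log T$, $v=-yz/(\mu xT)$ and $\epsilon=y^2/T\le1/c_0$. Then
\begin{align*}
\psi'&=\sqrt\mu\,(1-v-1/T),\\
y\ell'&=2\mu v-2\epsilon,\\
yv'&=v(1-2\mu v+2\epsilon)+(\epsilon+\mu Tv^2)(v-1+1/T).
\end{align*}
We consider $y\ge\bar y$, where $\bar y$ and the constants below are independent of the orbit. We have $v'<0$ at $v=1/2$, and $v'>0$ at $v=3/2$. So if $|v-1|\ge1/2$ at some point, then this persists and $\psi$ is unbounded. Hence $|v-1|<1/2$. The function $f=T(v-1)$ then satisfies $yf'=T(\mu v^2f+O(1))$. If $|f|$ exceeded a suitable constant, it would grow faster than any power of $y$. But $|f|\le T$, so
\begin{equation}\label{vbound}
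|v-1|\le C/T .
\end{equation}

Let $(\delta\ell,\delta v)$ be the difference of two escaping solutions. To subtract the equations, we first vary $\ell$, at the value of $v$ of the solution with the larger $T$. We then vary $v$, at the smaller $T$. Using \eqref{vbound}, this gives
\[
y\,\delta\ell'=2\mu\,\delta v+A_1\,\delta\ell,\qquad y\,\delta v'=A_2\,\delta v+O(\delta\ell),
\]
where $0\le A_1\le C$ and $A_2\ge y^2/C$.

If $|\delta v|>|\delta\ell|$ at $\bar y$, then this persists and $|\delta v|$ increases, contrary to \eqref{vbound}. The escaping orbits therefore meet $y=\bar y$ within a Lipschitz graph. This proves the first claim. The equations also give
\[
(\delta\ell^2+\delta v^2)'\ge-Cy^{-3}\delta\ell^2 .
\]
Hence $\delta\ell^2+\delta v^2$ cannot tend to zero unless it vanishes identically. Since $\delta v\to0$, the second claim follows. \qed

\section{The passage to the axis: Proof of Lemma~\ref{lem:passage}}\label{app:passage}

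We allow $R$ and $y_0$ to be complex, as in item (3). Put $x=RX$, $z=RZ$, $\tilde t=Rt$ and $\varepsilon=R^{-2}$. Then
\[
X'=-XZ-\varepsilon y,\qquad y'=X,\qquad Z'=\mu X^2-\mu\varepsilon ,
\]
which we solve for real $\tilde t\ge0$. For $\varepsilon=0$, either $(X,Z)\equiv(0,1)$, or $(X,Z)$ is a translate of $(\sqrt\nu\operatorname{sech}\tilde t,\tanh\tilde t)$. The solution tends to $(0,y_0+c,1)$, uniformly in the initial data.

Given $\delta>0$, choose $\tilde t_1$ so that the solution is $\delta$-close to this limit at $\tilde t_1$ for all small $\varepsilon$. As long as $|Z-1|\le1/4$ and $|y|\le M+c+1$, we have
\[
|X|\le\delta e^{-3(\tilde t-\tilde t_1)/4}+C|\varepsilon| .
\]
So $y$ and $Z$ change by $O(\delta)+o(1)$ until $\tilde t=4\log|R|$. Since $\delta$ is arbitrary, we have at that time
\[
x=O(R^{-1}),\qquad y=y_0+c+o(1),\qquad z=z_2=R(1+o(1)).
\]
For real data, this proves item (1).

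From here, we use $z$ as the independent variable, along the segment from $z_2$ to $0$, and write $r=|z|$. The equations are \eqref{weber}, with $\nu$ replaced by $\kappa=\nu/(1-x^2)$. The substitution $y=(z/R)^\nu y_1$, $x=(z/R)^\nu(x_1-y_1/z)$ gives
\[
\frac{dx_1}{dz}=\Big(\kappa z-\frac{\kappa+\nu}z\Big)x_1+\frac{\kappa-1}{z^2}\,y_1,\qquad
\frac{dy_1}{dz}=\frac{\kappa-\nu}z\,y_1-\kappa x_1 .
\]
Fix $r_0$ large. As long as $r\ge r_0$, $|x|\le1/10$ and $|y_1|\le M+c+1$, the first equation contracts at a rate of at least $\nu r/2$ as $r$ decreases. Therefore
\[
|x_1|\le C|R|^{-1}e^{-\nu(|z_2|^2-r^2)/4}+Cr^{-3},\qquad |x|\le Cr^{\nu-1}|R|^{-\nu}.
\]
In particular, $x=o(1)$ and $\int|x|^2r^{-1}dr=o(1)$. The second equation then gives $y_1=y_0+c+O(r^{-2})+o(1)$. The assumed bounds thus persist down to $r=r_0$.

For $r\le r_0$, Gronwall's inequality gives $(x,y)=O(R^{-\nu})$. Every limit of $R^\nu(x,y)$ solves \eqref{weber} along a ray, with $y/z^\nu\to y_0+c$. By (W1), it equals $(y_0+c)(x_*,y_*)$. Finally, the end point does not change under small deformations of the path of integration, so it is holomorphic in $(R,y_0)$. This proves items (2) and (3). \qed

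\section{Analytic fixed points: Proof of Lemma~\ref{lem:sectors}}\label{app:sectors}

If $q$ is hyperbolic, then the separatrices are the four local branches and the statement is standard. So suppose that $DG(q)$ is unipotent. Then $G=\exp\hat X$ for a unique formal vector field $\hat X\ne0$ with nilpotent linear part. This field preserves the area form, so it has a formal Hamiltonian $\hat H\ne0$ with $\hat H(q)=0$.

\textbf{Step (a): Resolution.} By finitely many blowups of real points, starting with $q$, we make $\hat H$ a monomial times a unit at every real point of the exceptional divisor. The lift of $\hat X$ is tangent to the divisor. Where it does not vanish, its first integral $\hat H$ already has the required form. So only zeros of $\hat X$ need to be blown up. By induction, $G$ lifts to an analytic diffeomorphism, and its fixed points on the divisor are the zeros of $\hat X$. At these points, it is unipotent and equals $\exp\hat X$, compare \cite{BCL}.

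We cut the surface along the divisor. A punctured neighbourhood of $q$ then becomes an annulus, whose inner boundary is a polygon. Its vertices are the points where two components of $\hat H=0$ cross. In local coordinates $(u,v)$, both $\hat H$ and the density of the area form are monomials times units. Computing the Hamiltonian vector field and its exponential, we find the following.

On an open edge $\{v=0\}$, either $G$ has no fixed point, or every point is fixed and locally
\begin{equation}\label{edge}
G(u,v)=\big(u+v^j(A+o(1)),\ v+O(v^{j+1})\big),\qquad A\ne0,\ j\ge1 .
\end{equation}
At a vertex,
\begin{equation}\label{vertex}
G(u,v)=\Big(u\big(1+u^iv^j(A+o(1))\big),\ v\big(1-u^iv^j(A'+o(1))\big)\Big),
\end{equation}
where $i+j\ge1$ and $AA'>0$. Indeed, $A'/A$ is the ratio of the two exponents of $\hat H$. These expressions only assert divisibility, so they hold for $G$ itself whenever the coordinate axes are convergent.

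\textbf{Step (b): Separatrices.} Consider a vertex where $\{u=0\}$ is exceptional and $\{v=0\}$ is a formal branch of $\hat H=0$. If $j\ge1$, then $v$ divides the convergent series $G-\mathrm{id}\neq0$. The branch is then an analytic curve of fixed points, and its two halves are separatrices.

If $j=0$, replace $v$ by an analytic coordinate that agrees with it to high order. We consider $u>0$; the case $u<0$ is similar. Replacing $G$ by $G^{-1}$ if necessary, we have $A,A'<0$. McGehee's theorem \cite{Mc} concerns analytic mappings $\mathrm{id}+(p_1,p_2)+\text{higher order terms}$, where $(p_1,p_2)$ is homogeneous of degree at least two, and where $p_1<0$, $p_2=0$ and $\partial_vp_2>0$ on the positive $u$-axis. It provides a stable curve $v=\varphi(u)$, which is Lipschitz for $u\ge0$ and analytic for $u>0$. Here it applies with $(p_1,p_2)=u^i(Au,-A'v)$, and the stable curve is a separatrix. The components of $G$ satisfy $\partial_vG_1=O(u^{i+1})$ and $\partial_vG_2=1-u^i(A'+o(1))$. Hence \eqref{vertex} holds in the coordinates $(u,v-\varphi(u))$.

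In either case, each real branch gives two separatrices. They have tangents at $q$, since they converge to points of the divisor.

\textbf{Step (c): Orbits.} In an open quadrant of \eqref{vertex}, the increments of $\log|u|$ and $\log|v|$ have fixed, opposite signs and comparable sizes. Every orbit therefore leaves the chart, and an orbit that starts close to the incoming axis leaves close to the outgoing one. Along an edge \eqref{edge}, the increments of $\log|v|$ are bounded by a constant times those of $u$. Nearby orbits therefore follow the edge from one vertex chart to the next. For an edge without fixed points, the same holds by continuity. At each vertex, one axis is incoming and the other is outgoing, so consecutive edges within a sector are traversed in the same direction.

Consequently, orbits that start close to $q$ follow the polygon, forwards and backwards, until they reach a separatrix, which they then follow away from $q$. Along a separatrix of fixed points, their steps tend to zero. By \eqref{vertex}, the open segments $u=\text{const}$ from the orbit to the separatrix are disjoint from their images. This proves item (1).

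If there are no separatrices, then the orbits follow the polygon for any prescribed number of turns. We choose both end points near a fixed compact piece of an edge. We join them to the edge by segments $u=\text{const}$, in a standard chart of the blowup. These segments are free, and they blow down to algebraic arcs of bounded degree. This proves item (2). \qed

\end{document}
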